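\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\bP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{UNIFORM BOUNDS FOR THE WILD RAMIFICATION AND THE DEFECT OF FUNCTION FIELDS OVER VALUATION RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}
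\maketitle

\begin{abstract}
Let $F$ be a function field in $n$ variables over an algebraically closed valued field $K$, of equal or mixed characteristic. We construct one rational subfield $F_0\subset F$ such that the inertia groups of the Galois closure of $F|F_0$ are bounded in terms of $n$ alone, at all valuations simultaneously. In particular, the defect is uniformly bounded. When $K$ has finite rank, we prove a quantitative global Abhyankar lemma that allows wild ramification and defect. Together, these results show that all the ramification of $F$ is absorbed by a single extension $E|F_0$ whose degree is bounded in terms of $n$ and the rank: the extension $FE|E$ is unramified at every valuation. There is no condition on the residue characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}

The defect is a central obstacle to local uniformization and to semistable reduction in residue characteristic $p>0$. Thatte \cite{V1,V2} described the ramification of degree $p$ extensions of arbitrary henselian valued fields, including those with defect. Kato and Thatte \cite{KT} went on to define upper ramification groups in this generality. These theories treat one valuation at a time.

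In this paper we ask how much wild ramification is needed to build a function field from a rational one, when all its valuations are considered together. We show that a bounded amount suffices, however complicated the field and its reduction are.

\subsection{Ramification at All Valuations}\label{setup}

Let $K$ be an algebraically closed field and let $A$ be a valuation ring of $K$, with maximal ideal $\m_A$ and residue field $k$ of characteristic $p\ge0$. Examples are $K=\overline{\mathbb Q}_p$, $K=\mathbb C_p$, and the trivial case $A=K$. Let $F|K$ be a finitely generated extension of transcendence degree $n\ge1$. We write $\Val(F)$ for the set of valuations $v$ of $F$ whose valuation ring $\cO_v$ contains $A$. These may have any rank.

For a finite Galois extension $L|F$ and $w\in\Val(L)$, the inertia group is
\[
I_w=\{\sigma\in\Gal(L|F)\mid \sigma(f)-f\in\m_w\ \text{for all } f\in\cO_w\}.
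\]
We say that a finite separable extension is \emph{everywhere unramified} if all the groups $I_w$ of its Galois closure are trivial. It is \emph{everywhere tame} if the order of each $I_w$ is invertible in $\cO_w$. An everywhere tame extension has no defect at any valuation. Put
\[
\mu(n)=4\,(n+1)^n\,n!\,(n+1)!.
\]

\subsection{Main Results}

\begin{thm}\label{main}
Assume that $A$ has finite rank $\rho$. There is a constant $C$, depending only on $n$ and $\rho$, such that $F$ has a separating transcendence basis $t_1,\dots,t_n$ with the following properties. Write $F_0=K(t_1,\dots,t_n)$.
\begin{enumerate}
\item[(i)] There is a Galois extension $E|F_0$ of degree at most $C$ such that $FE|E$ is everywhere unramified.
\item[(ii)] If $p>0$, there is a separable extension $E'|F_0$ of $p$-power degree at most $C$ such that $FE'|E'$ is everywhere tame.
\item[(iii)] For every integral projective $A$-scheme $\cX$ with function field $F$, there is a diagram of integral projective $A$-schemes
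\[
\cX\longleftarrow\cX'\longrightarrow\cE\longrightarrow\bP^n_A
\]
in which the outer maps are separable alterations of degree at most $C$ and the middle map is finite \'etale.
\end{enumerate}
\end{thm}

The middle map in (iii) is \'etale along the special fibre as well. The constant does not depend on $F$ or on $p$. We deduce the theorem from the next two results.

\begin{thm}\label{bounded}
Let $A$ be arbitrary. Then $F$ has a separating transcendence basis $t_1,\dots,t_n$ such that the following holds for $F_0=K(t_1,\dots,t_n)$ and the Galois closure $L$ of $F|F_0$.
\begin{enumerate}
\item[(i)] For every $w\in\Val(L)$, the group $I_w$ embeds in a product of $n$ symmetric groups on $\mu(n)$ letters.
\item[(ii)] For every $v\in\Val(F)$, the product of the ramification index, the inseparable residue degree and the defect of $F|F_0$ at $v$ is at most $\mu(n)$.
\end{enumerate}
In particular, $F|F_0$ is everywhere tame if $p>\mu(n)$.
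\end{thm}

\begin{thm}\label{abh}
Assume that $A$ has finite rank $\rho$ and put $d=n+\rho$. Let $L|F$ be a finite Galois extension, of any degree, whose inertia groups all have order dividing $m$.
\begin{enumerate}
\item[(i)] There is a separable extension $E|F$ of degree at most $m^{d^3}$ such that $LE|E$ is everywhere unramified.
\item[(ii)] If $p>0$, there is a separable extension $E'|F$ of $p$-power degree, bounded in terms of $m$ and $d$, such that $LE'|E'$ is everywhere tame.
\end{enumerate}
\end{thm}

The exponent in (i) cannot be replaced by a number smaller than $n$; see Proposition \ref{lower}.

\begin{rem}[Earlier work]
For a single valuation, Kuhlmann eliminates ramification in the Abhyankar case \cite{Ku1} and for immediate extensions of transcendence degree one \cite{Ku2}. Temkin's inseparable local uniformization \cite{T2} treats all valuations on a variety, after an extension whose degree is not controlled. The closest predecessor of Theorem \ref{abh} is Temkin's tame distillation theorem \cite{T3}, which gives an extension of $p$-power degree as in (ii), with no bound. Like him, we start from Pank's theorem and the compactness of $\Val(F)$. For the tame ramification of Galois cohomology classes, a bound of the same shape as (i) is due to Pirutka \cite{Pi}.

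The proof of Theorem \ref{bounded} uses Albanese's method of lowering multiplicities by projection (see \cite[\S2.5]{Ko}), and Mumford's ideas on linear stability and on the multiplicities of semistable cycles \cite{Mu}. Abhyankar \cite{Ab} already used Albanese's method to avoid wild ramification on threefolds. Resolution of singularities over perfect fields of characteristic large relative to the dimension is sketched in \cite{JS}, by the projection method of Jung and Bogomolov--Pantev. We claim no priority in that case ($A=K$ and $p$ large). Our concern is with all $p$, and with mixed characteristic.
\end{rem}

\subsection{Outline of the Contents}

Section 2 collects definitions and the known results that we use. In section 3 we construct a model of $F$ whose special fibre is reduced and has bounded multiplicities. A general projection of this model proves Theorem \ref{bounded} in section 4. Section 5, which is independent of sections 3 and 4, proves Theorem \ref{abh}. We prove Theorem \ref{main} in section 6. The last section contains the lower bound and describes what remains open.

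\section{Preliminaries}

\subsection{Definitions}

\begin{defn}\textbf{Models.}
A \emph{model} of $F$ is an integral projective $A$-scheme with function field $F$. It is flat and finitely presented over $A$, and its fibres have pure dimension $n$.
\end{defn}

The set $\Val(F)$ is the inverse limit of the models, and $\cO_v$ is the union of the local rings at the centres of $v$. It is a spectral space, so it is compact in the constructible topology. The map to each model is continuous for the constructible topologies.

If $A$ has finite rank $\rho$, every $A$-scheme of finite type is a noetherian topological space, being a finite union of its fibres. Every model then has dimension at most $n+\rho$, since every $v\in\Val(F)$ has rank at most $n+\rho$.

\begin{defn}\textbf{Defect.}
Superscripts $h$ and $sh$ denote henselization and strict henselization. For a finite extension $(F,v)|(F_0,v_0)$ with ramification index $e$ and residue degree $f$, the \emph{defect} is $[F_v^h:F_{0,v_0}^h]/ef$. Thus the product in Theorem \ref{bounded}(ii) equals $[F_v^{sh}:F_{0,v_0}^{sh}]$.
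\end{defn}

\subsection{Results from Valuation Theory}

\begin{thm}[{\cite[\S2]{KPR}; see also \cite[\S2.4]{T3}}]\label{pank}
In the absolute Galois group of a henselian valued field, the inertia subgroup has a closed complement.
\end{thm}

\begin{thm}[{Reduced fibre theorem; \cite{BLR}, \cite[\S3.5]{T1}}]\label{rft}
Let $A$ be as in \ref{setup}. The normalization of an integral flat $A$-scheme of finite type in a finite extension of its function field is finite over it and has reduced special fibre.
\end{thm}

We also use Robinson's theorem \cite{Ro}: an algebraically closed, nontrivially valued field is existentially closed in every valued extension field.

\subsection{Chow Forms and Semistability}

Let $W$ be a vector space of dimension $N$ over an algebraically closed field, regarded as the space of linear forms on $\bP^{N-1}$. The Chow form $R_Z$ of an effective $n$-cycle $Z$ is a polynomial in $(\sigma_0,\dots,\sigma_n)\in W^{\oplus(n+1)}$, of degree $\deg Z$ in each $\sigma_i$.

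Fix a basis $w_1,\dots,w_N$ and weights $a=(a_1,\dots,a_N)\in\Z^N$. Write $\sigma_i=\sum_j u_{ij}w_j$ and give $u_{ij}$ the weight $a_j$. For a nonzero polynomial $\Psi$ in the $u_{ij}$, or a tuple of polynomials, let $\ord_a\Psi$ be the least weight of a monomial that occurs in it. We need three standard facts.

\begin{enumerate}
\item[(C1)] \cite[Proposition 2.11]{Mu}. Let $Z$ be a variety and give $w_j$ the weight $a_j\ge0$. Let $s(r)$ be the least total weight of a monomial basis of the degree $r$ part of its homogeneous coordinate ring. Then $\ord_aR_Z=(n+1)!\lim_r s(r)/r^{n+1}$.
\item[(C2)] If $y$ is the point $w_2=\dots=w_N=0$ and $a=(1,0,\dots,0)$, then $\ord_aR_Z$ is the multiplicity of $Z$ at $y$.
\item[(C3)] \cite{KM}. Consider an $A$-flat finitely presented sheaf on $\bP^{N-1}_A$ whose fibres have $n$-dimensional support. The Chow form of the cycle of its generic fibre, scaled to be primitive, reduces to the Chow form of the cycle of its special fibre.
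\end{enumerate}

For (C2), note that $R_Z$ is invariant under $\SL_{n+1}$. So $\ord_aR_Z$ is the order at $t=0$ of $R_Z(\sigma_0+tw_1,\sigma_1,\dots,\sigma_n)$ for general $\sigma_i$ vanishing at $y$. This polynomial is proportional to the product of $\sigma_0+tw_1$ over the zero-cycle cut out on $Z$ by $\sigma_1,\dots,\sigma_n$.

Let $M$ be a representation of $\SL_N$ over $\Z$, free of finite rank. A vector over an algebraically closed field is \emph{semistable} if some homogeneous invariant of positive degree is nonzero on it. By the Hilbert--Mumford criterion, a nonzero tuple $\Psi$ of forms of degree $TN$ in the $u_{ij}$ is semistable for $\SL(W)$ if and only if
\begin{equation}\label{HM}
\ord_a\Psi\le T(a_1+\dots+a_N)\quad\text{for all bases of $W$ and all } a\in\Z^N.
\end{equation}

The next lemma is semistable reduction in invariant theory, which goes back to Seshadri. We include a proof because $A$ is arbitrary.

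\begin{lm}\label{git}
If $\Psi\in M_K$ is semistable, there are $g\in\SL_N(K)$ and $\lambda\in K^\times$ such that $\lambda g\Psi$ lies in $M_A$ and has semistable reduction.
\end{lm}

\begin{proof}
We may assume $A\ne K$. Let $A[M]$ be the ring of polynomial functions on $M_A$. We use two facts \cite{Se,FvdK}. First, the algebra of invariants in $A[M]$ is finitely generated; this follows by flat base change from $\Z$ or $\mathbb F_p$. Second, every invariant in a quotient of $A[M]$ by an invariant ideal has a power that lifts to an invariant in $A[M]$.

Choose homogeneous generators $f_i$ of positive degree. Scale $\Psi$ so that all $f_i(\Psi)$ lie in $A$ and one of them is a unit. Let $S$ be the image of $A[M]$ in the function field of the orbit of $\Psi$.

Suppose that $\m_AS=S$. Then $S$ contains $1/\varpi$ for some nonzero $\varpi\in\m_A$. A power of $1/\varpi$ lifts to an invariant in $A[M]$, whose value at $\Psi$ lies in $A$. This is absurd.

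Hence the function field of the orbit has a valuation ring that contains $S$ and dominates $A$. By Robinson's theorem, the orbit has a $K$-point in $M_A$. One of the $f_i$ is a unit at this point, so its reduction is semistable.
\end{proof}

\section{A Model with Bounded Multiplicities}

Throughout this section and the next, $A$ is arbitrary. We write $e(x_1,\dots,x_n;\cO)$ for the multiplicity of a system of parameters in a noetherian local ring $\cO$.

\begin{pr}\label{model}
There are a model $\cX$ of $F$ with reduced special fibre $X$, and a finite morphism $\varphi:\cX\to\bP^{N-1}_A$, with the following property. For every closed point $y\in X$ there are linear forms $l_0,\dots,l_n$ over $k$ such that $l_0(y)\neq0$, the functions $x_i=l_i/l_0$ form a system of parameters at $y$, and
\[
e(x_1,\dots,x_n;\cO_{X,y})\le4\,n!\,(n+1)!.
\]
\end{pr}

\subsection{Preparation for the Proof}

For a finite-dimensional $K$-subspace $W\subset F$, let $W^r$ be the span of the products of $r$ elements of $W$, and put
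\[
\delta(W)=n!\lim_{r\to\infty}\frac{\dim W^r}{r^n}.
\]
If $W\neq0$, then $\bigoplus_r W^r$ is the coordinate ring of a projective variety $Y_W$. Its function field $K(Y_W)$ is generated by the ratios of elements of $W$. We have $\delta(W)=\deg Y_W$ if $\dim Y_W=n$, and $\delta(W)=0$ otherwise.

\begin{lm}\label{alb}
There is a subspace $W\subset F$ with $[F:K(Y_W)]\le2\,n!$ such that
\begin{equation}\label{lin}
\delta(W)-\delta(W')\le2\,n!\,\dim(W/W')\quad\text{for every subspace } W'\subset W.
\end{equation}
\end{lm}

\begin{proof}
Let $V\ni1$ be a finite-dimensional subspace that generates the field $F$. For large $r$ put $N_r=\dim V^r$. Then $N_r$ grows like $r^n$, and $\delta(V^r)=(1+o(1))\,n!\,N_r$.

Choose $W\subset V^r$ that minimizes the integer $\delta(W)-2\,n!\dim W$. Then \eqref{lin} holds. Comparing $W$ with $V^r$ and using $\delta(W)\ge0$, we get
\[
\dim W\ge(\tfrac12+o(1))N_r .
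\]
If $\dim Y_W<n$, some $h\in V$ is transcendental over $K(Y_W)$. The spaces $W,hW,\dots,h^rW$ are then linearly independent in $V^{2r}$, so $\dim W=O(r^{n-1})$. Hence $\dim Y_W=n$ for large $r$.

Let $q=[F:K(Y_W)]$. After clearing denominators, a basis $e_1,\dots,e_q$ of this extension lies in some $V^j$. The inclusions $\bigoplus_i e_iW^s\subset V^{j+rs}$, for $s\to\infty$, give $q\,\delta(W)\le\delta(V^r)$. Since $Y_W$ spans its projective space, $\delta(W)\ge\dim W-n$. So $q\le(2+o(1))\,n!$, and therefore $q\le2\,n!$ for large $r$.
\end{proof}

Fix such a $W$. Let $N=\dim W$, let $R$ be the Chow form of $Y_W$, and put $T=2\,(n+1)!$.

\begin{lm}\label{weight}
For every basis of $W$ and all weights $a_j\ge0$, we have $\ord_aR\le T\sum_j a_j$.
\end{lm}

\begin{proof}
Let $W_i$ be the span of the basis vectors of weight at most $i$. The number $s(r)$ in (C1) is the sum, over integers $t\ge0$, of the codimension in $W^r$ of the span of the monomials of weight at most $t$. For $ir\le t<(i+1)r$, this span contains $W_i^r$. Hence
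\[
s(r)\le r\sum_{i\ge0}\bigl(\dim W^r-\dim W_i^r\bigr).
\]
By (C1) and \eqref{lin},
\[
\ord_aR\le(n+1)\sum_{i\ge0}\bigl(\delta(W)-\delta(W_i)\bigr)\le T\sum_{i\ge0}\dim(W/W_i)=T\sum_ja_j.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{model}}

The form $R$ need not be semistable, so we first multiply it by an auxiliary factor. Lemma \ref{weight} with $a=(1,\dots,1)$ shows that $c=TN-\deg R$ is nonnegative. Choose a basis $\lambda_1,\dots,\lambda_N$ of the dual of $W$ and put
\[
\Psi=\bigl(R\cdot\lambda_j(\sigma_0)^c\bigr)_{1\le j\le N}.
\]
This is a tuple of forms of degree $TN$. If $\min_j a_j=0$, then some $\lambda_j(\sigma_0)$ involves a variable of weight $0$. So $\ord_a\Psi=\ord_aR$, and the inequality in \eqref{HM} holds. Adding $1$ to every weight adds $TN$ to both sides. Hence \eqref{HM} holds for all $a$, and $\Psi$ is semistable.

By Lemma \ref{git}, there is a basis of $W$ in which a primitive multiple of $\Psi$ has semistable reduction $\overline\Psi$. Scale $R$ to be primitive in this basis, with reduction $\overline R$. By Gauss's lemma, $\overline R$ divides every entry of $\overline\Psi$. Thus
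\begin{equation}\label{red}
\ord_{(1,0,\dots,0)}\overline R\le\ord_{(1,0,\dots,0)}\overline\Psi\le T
\end{equation}
for every basis of the linear forms over $k$.

Use the chosen basis of $W$ to embed $Y_W$ in $\bP^{N-1}_K$, and take its closure in $\bP^{N-1}_A$. Let $\cX$ be the normalization of this closure in $F$. By Theorem \ref{rft}, the map $\varphi:\cX\to\bP^{N-1}_A$ is finite and the special fibre $X$ is reduced.

Let $q=[F:K(Y_W)]$. By (C3), applied to $\varphi_*\cO_\cX$, the cycle $\varphi_*[X]$ has Chow form $\overline R^{\,q}$. By (C2) and \eqref{red}, its multiplicity at every point is at most $qT\le4\,n!\,(n+1)!$. For $y\in X$, take general linear forms $l_1,\dots,l_n$ vanishing at $\varphi(y)$. The projection formula gives the required bound. \qed

\section{Proof of Theorem \ref{bounded}}

Let $\cX$, $X$ and $\varphi$ be as in Proposition \ref{model}, and let $\cL=\varphi^*\cO(1)$. Since $\cL$ is ample, we can choose $s\ge n+1$ such that the image $V$ of $H^0(\cX,\cL^s)$ in $H^0(X,\cL^s)$ surjects onto
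\begin{equation}\label{jets}
\bigoplus_{i=0}^n\cL^s\otimes\cO_{X,y_i}/\m_{y_i}^2
\end{equation}
for any $n+1$ distinct closed points $y_i$. A general $\sigma=(\sigma_0,\dots,\sigma_n)\in V^{\oplus(n+1)}$ has no common zero. It defines a finite morphism $\pi_\sigma:X\to\bP^n_k$ that is \'etale at some point.

Let $\deg_y\pi_\sigma$ be the multiplicity of the ideal generated in $\cO_{X,y}$ by the maximal ideal of $\pi_\sigma(y)$. It equals the rank of $\cO^h_{X,y}$ over $\cO^h_{\bP^n_k,\pi_\sigma(y)}$.

\subsection{General Projections of the Special Fibre}

The parameters in Proposition \ref{model} depend on the point. We need one projection that works at all points.

\begin{lm}\label{general}
For general $\sigma$ the following hold.
\begin{enumerate}
\item[(a)] $\deg_y\pi_\sigma\le\mu(n)$ for every closed point $y\in X$.
\item[(b)] Every closed fibre of $\pi_\sigma$ has at most $n$ points at which $\pi_\sigma$ is not \'etale.
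\end{enumerate}
\end{lm}

\begin{proof}
The multiplicity of a system of parameters is a constructible function in families. Indeed, it is the Euler characteristic of a Koszul complex, and generic flatness applies. So all the loci below are constructible.

(a) Fix $y$ and take $l_0$ and $x_1,\dots,x_n$ as in Proposition \ref{model}. The space
\[
V_y=\{\tau/l_0^s\mid\tau\in V,\ \tau(y)=0\}\subset\m_y
\]
contains $x_i,x_i^2,\dots,x_i^{n+1}$ for every $i$.

Consider any system of parameters $g_1,\dots,g_n$ with $g_i=x_i$ for some $i$. Let $\gamma$ run over the branches at $y$ of the curve defined by the $g_j$ with $j\ne i$. By the associativity formula, there are integers $m_\gamma\ge0$ such that
\[
e(g_1,\dots,g_{i-1},f,g_{i+1},\dots,g_n;\cO_{X,y})=\sum_\gamma m_\gamma\ord_\gamma f
\]
whenever $f\in\m_y$ vanishes on no branch. The linear subspace
\[
\{f\in V_y\mid\ord_\gamma f>(n+1)\ord_\gamma x_i\}
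\]
meets the span of $x_i,\dots,x_i^{n+1}$ only in $0$. So it has codimension at least $n+1$. Outside these finitely many subspaces, replacing $x_i$ by $f$ gives a system of parameters whose multiplicity is at most $n+1$ times the old one.

Replace $x_1,\dots,x_n$ in turn. Outside a subset of codimension at least $n+1$ in $V_y^{\oplus n}$, we obtain
\[
e(f_1,\dots,f_n;\cO_{X,y})\le(n+1)^n\cdot4\,n!\,(n+1)!=\mu(n).
\]
Suppose, for instance, that $\sigma_0(y)\ne0$, and put $b_i=\sigma_i(y)/\sigma_0(y)$. The fibre through $y$ is defined by the functions $f_i=(\sigma_i-b_i\sigma_0)/l_0^s$. The map $\sigma\mapsto(f_i)\in V_y^{\oplus n}$ is a trivial fibration. So the $\sigma$ that violate (a) at $y$ have codimension at least $n+1$. Since $\dim X=n$, this proves (a).

(b) Consider tuples of $n+1$ distinct points of which exactly $j$ are singular on $X$. Since $X$ is reduced, they form a family of dimension at most $n(n+1)-j$. Requiring these points to have the same image imposes $n^2$ conditions on $\sigma$. Requiring the Jacobian to vanish at the smooth ones imposes $n+1-j$ more. These conditions are independent, by the surjectivity onto \eqref{jets}. Since
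\[
n^2+(n+1-j)>n(n+1)-j,
\]
a general $\sigma$ admits no such tuple.
\end{proof}

\subsection{The Inertia Groups}

Lift a general $\sigma$ to $\cX$. The lifts have no common zero, because $\cX$ is proper over the local ring $A$. They define a finite morphism $\pi:\cX\to\bP^n_A$. Since $\cX$ is flat over $A$, the map $\pi$ is \'etale wherever $\pi_\sigma$ is. Hence $F$ is separable over the function field $F_0$ of $\bP^n_A$. Let $L$ be the Galois closure. Then $\Gal(L|F_0)$ acts faithfully on $\Omega=\Hom_{F_0}(F,L)$.

Let $w\in\Val(L)$. Composing $w$ with a valuation of its residue field can only enlarge $I_w$. So we may assume that $w$ is centred at a closed point $b$ of $\bP^n_A$, which lies in $\bP^n_k$. Let $\cO$ be the henselization of $\cO_{\bP^n_A,b}$. It embeds in the henselization of $F_0$ at $w$, which $I_w$ fixes. Therefore the decomposition
\[
(\pi_*\cO_\cX)_b\otimes\cO=\prod_{\pi(y)=b}\cO^h_{\cX,y}
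\]
partitions $\Omega$ into $I_w$-stable subsets $\Omega_y$. The cardinality of $\Omega_y$ is the rank of $\cO^h_{\cX,y}$ over the domain $\cO$.

This module is finite and torsion-free. The localization of $\cO$ at the prime $\m_A\cO$ is ind-\'etale over a Gauss valuation ring, and so it is a valuation ring. The module becomes free over it, and we may compute the rank modulo $\m_A$. Thus
\[
|\Omega_y|=\deg_y\pi_\sigma .
\]
By Lemma \ref{general}, every $\Omega_y$ has at most $\mu(n)$ elements, and at most $n$ of them have more than one. This proves (i). Each degree $[F_v^{sh}:F_{0,v_0}^{sh}]$ is the length of an orbit of an inertia group on $\Omega$, which proves (ii). If $p>\mu(n)$, then $p\nmid|I_w|$ by (i). \qed

\section{A Global Abhyankar Lemma and Proof of Theorem \ref{abh}}

In this section $A$ has finite rank, and $d$, $L|F$ and $m$ are as in Theorem \ref{abh}. Let $G=\Gal(L|F)$.

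For finitely many independent discrete valuations, one removes ramification by Krasner's lemma and weak approximation. Here infinitely many valuations may ramify, they are dependent, and $F$ need not be dense in their henselizations. We group them by their centres on a fixed model and induct on the dimension of the centres. Each step supplies the uniform estimate needed for the next.

\subsection{Preparation for the Proof}

\begin{defn}
A \emph{chart} on a model $B$ of $F$ consists of an \'etale morphism $U\to B$ of finite type and a finite \'etale algebra $N$ of rank $m$ on $U\times_B\Spec F$. We require a finite \'etale surjection $U'\to U$ such that $N^{|G|}$ and $L^m$ become isomorphic algebras on $U'\times_B\Spec F$. Here the exponents denote products of copies.
\end{defn}

Charts pull back to larger models. They have the following property.
\begin{enumerate}
\item[$(*)$] Let $\cO$ be a strictly henselian valuation ring whose fraction field $H$ contains $F$, and let $\Spec\cO\to U$ be a morphism compatible with $F\subset H$. If $L$ splits over $H$, then $N$ splits over $H$. If $N$ has an $H$-point, then $L$ splits over $H$.
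\end{enumerate}
This holds because $\Spec\cO$ lifts to $U'$ and $L|F$ is Galois.

\begin{lm}\label{charts}
There is a model $B$ of $F$ such that every $b\in B$ is the image of a point $u$ of a chart, with $k(u)=k(b)$.
\end{lm}

\begin{proof}
Fix $v\in\Val(F)$ and let $I=\Gal(LF_v^{sh}|F_v^{sh})$. By Theorem \ref{pank}, $I$ has a complement in $\Gal(LF_v^{sh}|F_v^h)$. Its fixed field $N_0$ has degree $|I|$ over $F_v^h$, and
\[
N_0\otimes_{F_v^h}F_v^{sh}=LF_v^{sh}.
\]
Put $N=N_0^{m/|I|}$. Then $N^{|G|}$ and $L^m$ become isomorphic over a finite unramified extension of $F_v^h$.

The ring $\cO_v^h$ is a filtered colimit of rings of affine \'etale schemes over models. So these data descend to a chart $U$ on some model $B_v$, together with a map $\Spec\cO_v^h\to U$. Let $u$ be the image of the closed point and let $b$ be the centre of $v$. Since $k(u)$ lies in the residue field of $v$, we may enlarge $B_v$ so that $k(u)=k(b)$.

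Now $U\to B_v$ has a section over a dense open subset of $\overline{\{b\}}$. The valuations centred in that subset form a neighbourhood of $v$ in the constructible topology. Finitely many such neighbourhoods cover $\Val(F)$. Take $B$ dominating the corresponding models.
\end{proof}

Fix this $B$. For a finite separable extension $E|F$, let $Z(E)\subset B$ be the closure of the set of centres of the $v\in\Val(E)$ that ramify in $LE$.

\begin{lm}\label{closure}
Every generic point of $Z(E)$ is the centre of a valuation that ramifies in $LE$. We have $\dim Z(E)\le d-1$, and $Z(E_1)\subset Z(E)$ if $E\subset E_1$.
\end{lm}

\begin{proof}
For $\sigma\in\Gal(LE|E)$, the condition $\sigma\in I_w$ is closed in the constructible topology of $\Val(LE)$. So the set of centres is closed in the constructible topology of $B$. Its Zariski closure therefore consists of the specializations of its points. This proves the first assertion. The second follows because only the trivial valuation is centred at the generic point of $B$. The third is clear.
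\end{proof}

\subsection{Proof of Theorem \ref{abh}(i)}

It suffices to apply the following proposition at most $d$ times, starting from $E=F$.

\begin{pr}\label{step}
If $Z(E)\ne\emptyset$, there is a separable extension $E_1|E$ of degree at most $m^{d^2}$ such that $Z(E_1)$ contains no generic point of $Z(E)$.
\end{pr}

\begin{proof}
Let $b_1,\dots,b_r$ be the generic points of $Z(E)$, and let $R$ be the semilocal ring of $B$ at these points. For each $b_j$, choose a chart $U_j$ and a point $u_j$ as in Lemma \ref{charts}. Put $R'=\prod_j\cO_{U_j,u_j}$. The algebras on the charts give an \'etale algebra $N$ of rank $m$ over $E\otimes_RR'$.

Since $\Spec R$ is a noetherian space, there is a finitely generated ideal $\fj$ with zero set $\{b_1,\dots,b_r\}$. The ring $R/\fj^c$ is a product of local rings of dimension zero, and these are henselian. As $k(u_j)=k(b_j)$, we have
\begin{equation}\label{dense}
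R/\fj^c\cong R'/\fj^cR'\qquad\text{for all } c\ge1.
\end{equation}

Let $Y$ run over the base changes to $\Spec R$ of the models of $E$ that dominate $B$. We may restrict to those on which $\fj\cO_Y$ is invertible. Let $Y^\circ$ be the complement of the divisor $V(\fj\cO_Y)$. This divisor is a proper closed subset of $Y$ that meets every nonempty closed subset. Hence both it and $Y^\circ$ have dimension at most $d-1$.

\medskip
\noindent\textbf{Step 1. For large $Y$, the algebra $N$ extends to a finite \'etale algebra on $Y^\circ\otimes_RR'$.}
Consider a point of the inverse limit of these schemes. Its local ring $\cO$ is a localization of $\cO_v\otimes_RR'$, where $v\in\Val(E)$ is centred at a proper generization of some $b_j$. So $\cO$ is a valuation ring, essentially \'etale over $\cO_v$.

The centre of $v$ lies outside $Z(E)$, so $v$ is unramified in $LE$. By $(*)$, the algebra $N$ splits over the fraction field of $\cO^{sh}$. The integral closure of $\cO$ in $N$ is therefore finite \'etale. The residue field is infinite, so this closure equals $\cO[z]$ for some $z$ with unit discriminant.

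For a given $z$, the condition that its characteristic polynomial is integral with unit discriminant holds on a quasi-compact open neighbourhood. Finitely many such neighbourhoods, with elements $z_\alpha$, cover the limit. On their overlaps, each $z_\beta$ is an integral polynomial in $z_\alpha$. These finitely many conditions descend to some $Y$, and the algebras generated by the $z_\alpha$ glue there. Fix this $Y$.

\medskip
\noindent\textbf{Step 2. Choice of $d^2$ polynomials.}
By prime avoidance, there are $d$ homogeneous forms with no common zero on $V(\fj\cO_Y)$. They give an affine open cover $Y_1,\dots,Y_d$ of $Y$. Each $Y_i\cap Y^\circ$ is affine, say equal to $\Spec S_i$. Let $N_i$ be the finite \'etale $S_i\otimes_RR'$-algebra from Step 1. The spectrum of $S_i\otimes_RR'$ is a noetherian space of dimension at most $d-1$.

Given finitely many points of this spectrum, some element of $N_i$ has nonzero discriminant at all of them. Indeed, the discriminant of a general linear combination of module generators is a nonzero polynomial over each residue field. We can choose the coefficients from an infinite subset of $A$ whose elements have distinct residues.

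Choose $z_{i1}$ with nonzero discriminant at the generic points. Choose $z_{i2}$ with nonzero discriminant at the generic points of the zero set of the first discriminant, and continue with the common zero set. We get $z_{i1},\dots,z_{id}\in N_i$ whose characteristic polynomials $P_{ij}$ have discriminants $\Delta_{ij}$ satisfying
\begin{equation}\label{one}
\sum_jh_{ij}\Delta_{ij}=1\qquad\text{for some } h_{ij}\in S_i\otimes_RR'.
\end{equation}

\medskip
\noindent\textbf{Step 3. Approximation.}
Write the $h_{ij}$ and the coefficients of the $P_{ij}$ as finite sums of tensors $s\otimes r'$. Choose $a\ge1$ such that $\fj^as\subset\cO(Y_i)$ for every $i$ and every $s$ that occurs for that $i$. Put
\[
a'=a+am(m-1),\qquad c=a+2a'+1.
\]
By \eqref{dense}, we can replace each $r'$ in the non-leading coefficients by an element of $R$ congruent to it modulo $\fj^c$. This gives monic polynomials $\widetilde P_{ij}\in E[T]$ of degree $m$. Let $E_1$ be generated over $E$ by one root of each $\widetilde P_{ij}$ that is separable. Then $[E_1:E]\le m^{d^2}$.

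\medskip
\noindent\textbf{Step 4. Valuations centred at $b_1,\dots,b_r$.}
Let $v\in\Val(E_1)$ be such a valuation. Its centre on $Y$ lies in some $Y_i$, and $\fj\cO_v=g\cO_v$ with $0\ne g\in\m_v$. The chosen point of the corresponding chart has trivial residue extension, so there is an $R$-homomorphism $R'\to\cO_v^h$. We use it to regard the $P_{ij}$ as polynomials over the henselization of $E_1$.

The $h_{ij}$ and the coefficients of the $P_{ij}$ have value at least $-a\,v(g)$. By \eqref{one}, there is a $j$ with $v(\Delta_{ij})\le a\,v(g)$. Put
\[
Q(T)=g^{am}P_{ij}(T/g^a),\qquad\widetilde Q(T)=g^{am}\widetilde P_{ij}(T/g^a).
\]
These are monic polynomials over $\cO_v^h$, congruent modulo $g^{2a'+1}$. The discriminant of $Q$ has value at most $a'v(g)$. In particular $\widetilde P_{ij}$ is separable, so $\widetilde Q$ has a root $\theta\in\cO_v$.

We have $v(Q(\theta))>2a'v(g)$. The discriminant of $Q$ lies in the ideal $(Q,Q')$, so $v(Q'(\theta))\le a'v(g)$. By Hensel's lemma, $Q$ has a root in $\cO_v^h$. Since $\Delta_{ij}\ne0$, the element $z_{ij}$ generates $N$ over the henselization, and so $N$ has a point there. By $(*)$, the valuation $v$ is unramified in $LE_1$. Lemma \ref{closure} completes the proof.
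\end{proof}

\subsection{Proof of Theorem \ref{abh}(ii)}

Let $\widetilde E|F$ be the Galois closure of the extension in (i), with group $H$. Its order is bounded in terms of $m$ and $d$. Since $L\widetilde E|\widetilde E$ is everywhere unramified, it suffices to make $\widetilde E|F$ everywhere tame. If $p\nmid|H|$, take $E'=F$. So assume that $p$ divides $|H|$.

For each prime $\ell\ne p$, let $H_\ell$ be a Sylow $\ell$-subgroup, possibly trivial. The greatest common divisor of the indices $[H:H_\ell]$ is the $p$-part of $|H|$. Let $q$ be the least power of $p$ with $q\ge|H|^2$, so that $q\le|H|^3$. Then $q=\sum_\ell c_\ell[H:H_\ell]$ for some integers $c_\ell\ge0$. The \'etale $F$-algebra
\[
N=\prod_\ell\bigl(\widetilde E^{H_\ell}\bigr)^{c_\ell}
\]
has rank $q$.

Cover a model of $F$ by $n+1$ affine open sets $\Spec S_i$, $0\le i\le n$. For each $i$, choose a generator of $N$ whose characteristic polynomial $P_i$ lies in $S_i[T]$. Choose a nonzero multiple $g_i\in S_i$ of its discriminant such that $\widetilde E|F$ is unramified at every valuation whose ring contains $S_i[1/g_i]$.

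Put $E_{-1}=F$. Inductively, choose $u_i\in S_i$ such that $P_i(T)+g_i^3u_i$ is separable and irreducible over $E_{i-1}$, and let $E_i$ be obtained by adjoining a root. Such a $u_i$ exists by Hilbert's irreducibility theorem, applied to the absolutely irreducible polynomial $P_i(T)+g_i^3U$. Precisely, let $t\in S_i$ belong to a separating transcendence basis. Every separable Hilbert subset of $E_{i-1}$ contains $\alpha+\beta t$ for all $(\alpha,\beta)$ in a nonempty Zariski open subset of $K^2$ \cite[\S\S12.2, 13.2]{FJ}. We take $\alpha,\beta\in A$.

The field $E'=E_n$ has degree $q^{n+1}$ over $F$. Let $v\in\Val(E')$, with $S_i\subset\cO_v$. If $v(g_i)=0$, then $v$ is unramified in $\widetilde EE'$. If $v(g_i)>0$, the argument of Step 4 shows that $P_i$ has a root in the henselization of $E'$ at $v$. The decomposition group of $\widetilde EE'|E'$ then lies in a conjugate of some $H_\ell$, and so has order prime to $p$. In both cases $v$ is tame. \qed

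\section{Proof of Theorem \ref{main}}

Choose $F_0$ and $L$ as in Theorem \ref{bounded}. The inertia groups of $L|F_0$ have order dividing $m=(\mu(n)!)^n$. Apply Theorem \ref{abh} to $L|F_0$. Let $E$ be the Galois closure of the extension given by its first part, and let $E'$ be given by its second part. Then $LE|E$ is everywhere unramified and $LE'|E'$ is everywhere tame. This proves (i) and (ii), with
\[
C=\Bigl(\bigl(m^{(n+\rho)^3}\bigr)!\Bigr)^{3(n+1)}.
\]

For (iii), let $\Gamma=\Gal(LE|E)$. The models of $LE$ on which $\Gamma$ acts are cofinal, as one sees by taking the closure of the generic point in a product of conjugate models. For $1\ne\sigma\in\Gamma$, consider the fixed subschemes of $\sigma$ on these models. Their underlying sets have inverse limit $\{w\mid\sigma\in I_w\}$, which is empty. By compactness, one of them is empty.

Hence $\Gamma$ acts freely on some model $\mathcal Y$ of $LE$ that dominates both $\cX$ and $\bP^n_A$. Put
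\[
\cX'=\mathcal Y/\Gal(LE|FE),\qquad\cE=\mathcal Y/\Gamma .
\]
These are models of $FE$ and $E$, and $\cX'\to\cE$ is finite \'etale. The maps from $\mathcal Y$ to $\cX$ and $\bP^n_A$ factor through them. Finally, $[FE:F]\le[E:F_0]\le C$. \qed

\medskip
We record two consequences. The first reduces desingularization, up to a bounded degree, to covers of $\bP^n$ of bounded degree.

\begin{cor}\label{transfer}
In Theorem \ref{main}(iii), suppose that $\cE$ has an alteration of degree $r$ that is smooth (respectively semistable) over $A$. Then $\cX$ has such an alteration of degree at most $Cr$.
\end{cor}

\begin{proof}
Pull back the finite \'etale map $\cX'\to\cE$ to the given alteration and take a connected component.
\end{proof}

The second bounds the number of degree $p$ steps, of the kind studied in \cite{V1,V2}, that occur at any valuation.

\begin{cor}
Let $A$ be arbitrary with $p>0$, and let $F_0$ be as in Theorem \ref{bounded}. For $v\in\Val(F_0)$, let $F^t_{0,v}$ be the maximal tame extension of the henselization. Then $LF^t_{0,v}|F^t_{0,v}$ is a tower of at most $n\mu(n)/(p-1)$ cyclic extensions of degree $p$. In mixed characteristic, they are Kummer extensions.
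\end{cor}

\begin{proof}
The Galois group is a $p$-group whose order divides $(\mu(n)!)^n$. In mixed characteristic, $K$ contains a primitive $p$-th root of unity.
\end{proof}

\section{Limits of the Results}

The exponent in Theorem \ref{abh}(i) must grow with the dimension, even for tame ramification.

\begin{pr}\label{lower}
Let $A=K=\mathbb C$, let $n\ge2$, and let $\ell\ge n$ be an odd prime. There is a Galois extension $L|F$ of function fields in $n$ variables, with inertia groups of order dividing $\ell$, such that $\ell^n$ divides $[E:F]$ whenever $LE|E$ is everywhere unramified.
\end{pr}

\begin{proof}
Let $J$ be an abelian variety of dimension $n-1$, and let $M$ be the $\ell$-th power of a line bundle defining a principal polarization. The elements killed by $\ell$ in the theta group of $M$ form a group $G$ of order $\ell^{2n-1}$. It acts on $Y=\bP(M\oplus\cO_J)$, covering the translations by $J[\ell]$. The only nontrivial stabilizer is the centre, of order $\ell$, which fixes the two distinguished sections. Let $L|F$ be the extension of function fields of $Y\to Y/G$.

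Let $D'$ be one of these sections, and let $D$ be its image in the smooth variety $Y/G$. The pullback of $D$ is $\ell D'$, and $(D')^n=\pm\ell^{n-1}(n-1)!$. Hence $D^n=\pm(n-1)!$.

Suppose that $LE|E$ is everywhere unramified. Then at every $v\in\Val(E)$, a local equation of $D$ is a unit times an $\ell$-th power in $E$. By compactness, the pullback of $D$ to some normal model of $E$ is $\ell$ times a Cartier divisor. So $\ell^n$ divides $[E:F]\,(n-1)!$, and $\ell\nmid(n-1)!$.
\end{proof}

For $0<p\le\mu(n)$, our results bound the defect and concentrate it in one extension of bounded degree, but they do not show that it can be removed from $F|F_0$ itself. In particular, we do not prove local uniformization or semistable reduction; Corollary \ref{transfer} leaves open the case of covers of $\bP^n$ of bounded degree. We also do not know whether the constant in Theorem \ref{main} can be made independent of the rank of $A$, as the one in Theorem \ref{bounded} is.

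\end{document}
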